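# Resolution of singularities in symplectic and almost complex geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked for a notion of singular symplectic variety and posed the problem of resolving its singularities. We prove Hironaka's principalization and embedded resolution theorems for pseudoholomorphic ideals on an arbitrary smooth almost complex manifold. This gives a class of singular symplectic subvarieties that contains all complex analytic singularities and can be resolved by symplectic blow-ups. We also prove that every compact symplectic orbifold, and every symplectic quotient of a closed manifold by a compact connected group, has a resolution by a symplectic manifold.

## 1. Introduction

Gromov [Gr, p. 343] asked whether one can define singular symplectic (sub)varieties, and raised the problem of resolving them. The best previous results are as follows.

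* **Definitions.** Farajzadeh Tehrani, McLean and Zinger [FMZ] treat normal crossings. Mj and Sen [MjS] define symplectic stratified spaces and embed the compact integral ones in projective space.
* **Orbifolds.** Symplectic resolutions are known for isolated singularities [MW, CFM], torus quotients [NP], homogeneous isotropy [MuR], and dimension four [Ch, MR]. Abouzaid and Bai [AB] resolve normally complex orbifolds in a topological setting.
* **Singular quotients.** Meinrenken and Sjamaar [MeS] desingularize symplectic quotients partially, ending with an orbifold.
* **Almost complex zero sets.** Zhang [Zh] proved that the zero set of a nonzero pseudoholomorphic section of a line bundle is a pseudoholomorphic subvariety in real dimension four.

Let $\mathcal A$ be the sheaf of smooth complex-valued functions on a manifold $M$. An *ideal* is a locally finitely generated sheaf of ideals $\mathcal I\subset\mathcal A$, and $V(\mathcal I)$ is its zero set.

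**Definition.** Let $J$ be a smooth almost complex structure. An ideal is *$J$-holomorphic* if every vector field of type $(0,1)$ maps it into itself. Equivalently, its local generators satisfy
$$\bar\partial_J f_i=\sum_j\alpha_{ij}f_j$$
for some smooth forms $\alpha_{ij}$. A *symplectic subvariety* of $(M,\omega)$ is an ideal that, near each point, is holomorphic for some $\omega$-tame $J$.

Call functions $z_1,\dots,z_k$ *independent* at a point if they define a submersion to $\mathbb C^k$ there. An ideal is *smooth of codimension $k$* if it is generated by $k$ independent functions near each of its zeros. For $X=V(\mathcal I)$, let $X^{\rm reg}$ be the set of points of $X$ near which $\mathcal I$ is smooth.

**Theorem A.** Let $(M,J)$ be a connected almost complex manifold, and let $\mathcal I\ne0$ be a $J$-holomorphic ideal with compact zero set $X$.

1. There is a finite composition $p:\widetilde M\to M$ of blow-ups along almost complex submanifolds lying over $X$ such that $J$ lifts smoothly at every stage, the exceptional divisors have simple normal crossings, and $p^*\mathcal I=\prod\mathcal E_i^{a_i}$. Here the $\mathcal E_i$ are the ideals of the components $E_i$ of the exceptional divisors. The sequence depends only on $\mathcal I$, not on $J$.
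2. Suppose $X^{\rm reg}$ is dense in $X$ and has constant dimension. Then there is a sequence of such blow-ups, with centers over $X\setminus X^{\rm reg}$, after which the closure $\widetilde X$ of $X^{\rm reg}$ is a compact almost complex submanifold and $\widetilde X\setminus X^{\rm reg}$ is a simple normal crossings divisor in it.
3. In either case, if a symplectic form $\omega$ tames $J$, then the lifted structure is tamed by a symplectic form equal to $p^*\omega$ outside any prescribed neighborhood of the exceptional set.

Parts 2 and 3 resolve the singularities of symplectic subvarieties. We assume neither integrability nor real analyticity of $J$, and no local model for $X$.

**Corollary.** In Theorem A, $X$ is a finite disjoint union of locally closed almost complex submanifolds. Suppose moreover that $M$ is closed and that $X$ is the zero set of a section $\sigma\not\equiv0$ of a complex line bundle $L$ with connection, with $\nabla^{0,1}\sigma=0$. Then $X$ is a finite union of images of closed almost complex manifolds of real dimension $\dim M-2$ under somewhere immersive pseudoholomorphic maps. A positive integral combination of these is Poincaré dual to $c_1(L)$.

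This extends Zhang's theorem on sections to every dimension.

**Theorem B.** Let $X$ be a compact effective symplectic orbifold, or a quotient $\mu^{-1}(0)/G$ of a closed Hamiltonian manifold by a compact connected group. Let $X^\circ$ be its principal stratum and $U$ a neighborhood of $X\setminus X^\circ$. Then there are a closed symplectic manifold $\widetilde X$ and a continuous surjection $\widetilde X\to X$ that is a diffeomorphism over $X^\circ$ and a symplectomorphism over $X\setminus U$.

Some restriction on the singularities is necessary: §7 gives a symplectic stratified space in the sense of [MjS] with no resolution. We do not treat equations with an additional conjugate-linear term. In particular, Zhang's question about arbitrary intersections of almost complex submanifolds is not settled here.

**Method and credit.** Theorem A follows the organization of Hironaka's proof [Hi] due to Włodarczyk [Wł] and Kollár [Ko]. There are two obstacles. An almost complex structure usually does not lift smoothly to a blow-up. An almost complex manifold also usually has no complex hypersurfaces, even locally, so there is nothing on which to induct.

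We overcome the first obstacle by blowing up holomorphic ideals. For the second, we change $J$ so that a hypersurface of maximal contact becomes complex, and show that no later center detects the change.

Theorem B has an independent, short proof. It combines an analogue of the divisorialification of Bergh and Rydh [Be, BR] with symplectic cuts in the manner of [NP].

## 2. Holomorphic ideals

### Basic properties

An ideal is holomorphic exactly when
$$d\mathcal I\subset\Omega^{1,0}_J+\mathcal I\,\Omega^1.\tag{1}$$
Sums, products and pseudoholomorphic pullbacks of holomorphic ideals are holomorphic. At a zero of $\mathcal I$, each $f\in\mathcal I$ has complex-linear differential. For such functions, independence means linear independence of the differentials over $\mathbb C$. The zero set of a smooth holomorphic ideal is an almost complex submanifold.

Write $J\equiv J'\bmod\mathcal T$ if $\Omega_J^{1,0}+\mathcal T\Omega^1=\Omega_{J'}^{1,0}+\mathcal T\Omega^1$. By (1), **an ideal containing $\mathcal T$ is then $J$-holomorphic if and only if it is $J'$-holomorphic.**

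**Lemma 2.1.** A symplectic subvariety is holomorphic for a globally defined tame $J$.

*Proof.* Fix a compatible $J_0$. The tame structures are those whose $(0,1)$-bundle is the graph of a map $\mu:T^{0,1}_{J_0}\to T^{1,0}_{J_0}$ of norm less than one. This condition is convex. So is the condition that all the fields $\xi+\mu\xi$ preserve $\mathcal I$. Patch the local choices of $\mu$ by a partition of unity. ∎

**Examples.**

(a) An ideal generated by holomorphic functions, in charts whose standard complex structure is tame, is a symplectic subvariety. The transition maps need not be holomorphic.

(b) Let $C$ be a closed symplectic submanifold. Choose a compatible complex structure on its symplectic normal bundle, and a tubular neighborhood. The fiberwise complex-linear functions generate a smooth ideal. It is holomorphic for local product structures, which are tame near $C$. Adding the pullback of a symplectic subvariety of $C$ gives a symplectic subvariety of $M$. By the Gromov–Tischler embedding theorem, every symplectic subvariety of a closed integral symplectic manifold is therefore one of some $\mathbb{CP}^N$.

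(c) Let $f:M\to Y$ be a smooth map to a complex manifold, and $\mathcal Z$ a coherent analytic ideal on $Y$. Let $\Theta_y\subset T_yY$ consist of the values of holomorphic vector fields preserving $\mathcal Z$. Suppose that at each zero $x$ of $f^*\mathcal Z$, the map $T_xM\to T_{f(x)}Y/\Theta_{f(x)}$ is surjective and complex-linear for some tame structure. Then $f^*\mathcal Z$ is a symplectic subvariety.

To see this, extend $\Theta_{f(x)}$ to a bundle $\Theta$ spanned by such fields. Near $x$, the kernel of $T_{\mathbb C}M\to f^*(T^{1,0}Y/\Theta)$ is a bundle whose sections preserve $f^*\mathcal Z$. Extend $T_x^{0,1}$ to a subbundle of it.

### Order and division

We use two classical theorems.

* **Malgrange** [Ma, Ch. VI]. A smooth function belongs to an ideal generated by finitely many complex-valued real analytic functions if its Taylor series at every point belongs to the corresponding formal ideal.
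* **Aronszajn** [Ar]. Let $P$ be a real second order elliptic operator with smooth coefficients on a connected open set. A smooth vector-valued function satisfying $|Pf|\le c(|f|+|df|)$ and vanishing to infinite order at one point is zero.

Fix a smooth holomorphic ideal $\mathcal N$, possibly zero, and put $N=V(\mathcal N)$. We identify ideals of $\mathcal A/\mathcal N$ with ideals containing $\mathcal N$, and take products in the quotient.

In coordinates $(u,\bar u,y)$ centered at $x\in N$, with $\mathcal N=(u)$, Taylor expansion maps $\mathcal A/\mathcal N$ to $\mathbb C[[\bar u,y]]$. Let $\operatorname{ord}_x\mathcal I$ be the order of the image of $\mathcal I$. Let $D\mathcal I$ be generated by $\mathcal I$ and its derivatives along all complex vector fields preserving $\mathcal N$. Then $\operatorname{ord}_x\mathcal I\ge d$ exactly when $x\in V(D^{d-1}\mathcal I)$. Taking commutators shows that $D\mathcal I$ is holomorphic whenever $\mathcal I$ is.

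**Lemma 2.2.** Let $\mathcal I\subset\mathcal A/\mathcal N$ be holomorphic.

(a) Let $\mathcal C\supset\mathcal N$ be smooth and holomorphic, with connected zero set $C$. If $\operatorname{ord}\mathcal I\ge d$ on a nonempty open subset of $C$, then $\mathcal I\subset\mathcal C^d$.

(b) If $\operatorname{ord}_x\mathcal I=\infty$, then $\mathcal I=0$ along the component of $N$ containing $x$.

*Proof.* The generators $f$ of a holomorphic ideal, restricted to $C$, satisfy $\bar\partial f=\alpha f$. For a local frame $Z_i$ of $T^{1,0}C$, the operator $\sum Z_i\bar Z_i$ has real elliptic principal part. By Aronszajn's theorem, if $f|_C$ vanishes to infinite order somewhere, it vanishes on all of $C$.

In (a), it follows that $D^{d-1}\mathcal I$ vanishes on $C$. Choose coordinates $(z,\bar z,y)$ with $\mathcal C=(z)$ and with the generators of $\mathcal N$ among the $z_i$. At a point of $C$, let $I$ be the image of $D^{d-1}\mathcal I$ in $\mathbb C[[\bar z,y]]$. Then $I\subset(\bar z)$.

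There are $(0,1)$-fields $\xi_i$ with $\xi_i\bar z_j=\delta_{ij}$. They act on this ring and preserve $I$. Suppose $I\subset(\bar z)^k$ with $k\ge1$, and let $f_k$ be the part of $f\in I$ of degree $k$ in $\bar z$. Then
$$0\equiv\xi_if\equiv\partial f_k/\partial\bar z_i\pmod{(\bar z)^k},$$
so $f_k=0$. By induction, $I=0$. The Taylor series of every element of $\mathcal I$ therefore lies in $\mathcal C^d+\mathcal N$ at every point. Malgrange's theorem gives (a).

In (b), the first paragraph shows that $\mathcal I$ vanishes on the component. Now apply (a) with $\mathcal C=\mathcal N$. ∎

### Blow-ups

Let $\mathcal C$ be a smooth ideal of positive codimension, with zero set $C$. In coordinates with $\mathcal C=(z_1,\dots,z_k)$, its blow-up $p:\widetilde M\to M$ is $\mathrm{Bl}_0\mathbb C^k\times\mathbb R^l$. A typical chart has coordinates $t=z_1$, $w_i=z_i/z_1$ and $y$, and the exceptional ideal $p^*\mathcal C$ is $(t)$.

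As in [BCL], a smooth map $g$ lifts uniquely to $\widetilde M$ whenever $g^*\mathcal C$ is locally generated by one function $h$ with nowhere dense zero set. Indeed, the functions $g^*z_i/h$ generate the unit ideal and so define a map to $\mathbb{CP}^{k-1}$. Hence the local models glue, and diffeomorphisms and isotopies preserving $\mathcal C$ lift.

Call a time-dependent real vector field $v$ *$\mathcal T$-small* if $\theta(v)\in\mathcal T$ for every $(1,0)$-form $\theta$, with coefficients smooth in time.

**Lemma 2.3.** Let $\mathcal C$ be smooth and $J$-holomorphic. Let $\mathcal T\subset\mathcal C$ be an ideal, and put $\mathcal T'=t^{-1}p^*\mathcal T$.

(a) $J$ lifts to a smooth structure $\widetilde J$, which is standard on the projective fibers of $p$.

(b) If $J\equiv J'\bmod\mathcal T$, their lifts are congruent modulo $\mathcal T'$.

(c) The flow of a $\mathcal T$-small field preserves $\mathcal C$. Its lift is generated by a $\mathcal T'$-small field.

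(d) Any vector field near a point of $C$, after subtraction of a $(0,1)$-field, becomes a field $\xi$ for which $\widetilde\xi=t\xi$ extends smoothly to each chart of the blow-up. One has
$$\widetilde\xi(t^{-m}f)=t^{1-m}\xi f-m(\xi t)\,t^{-m}f.\tag{2}$$

(e) If $C$ is compact and a symplectic form $\omega$ tames $J$, then $\widetilde J$ is tamed by a symplectic form equal to $p^*\omega$ outside any given neighborhood of $p^{-1}C$.

*Proof.* (a) Complete the forms $\theta_i=\partial_Jz_i=dz_i-\sum z_j\alpha_{ij}$ to a frame $\theta_i,\beta_a$ of $\Omega^{1,0}$. On the chart, consider
$$p^*\theta_1,\qquad p^*\beta_a,\qquad t^{-1}(p^*\theta_i-w_i\,p^*\theta_1)\quad(i>1).\tag{3}$$
Each of the last forms equals $dw_i$ plus a smooth combination of pulled-back forms. So the forms (3) are smooth, and they span $p^*\Omega^{1,0}$ where $t\ne0$.

Suppose they all annihilate a real tangent vector $v$ at a point with $t=0$. There $p^*\theta_i=w_ip^*\theta_1$, so $dp(v)=0$. Thus $v$ is tangent to a fiber, on which the last forms restrict to $dw_i$. Hence $v=0$. The forms (3) therefore define the required structure.

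(b) In (3), replace $\theta_i$ and $\beta_a$ by $(1,0)$-forms for $J'$ congruent to them modulo $\mathcal T$. The frame changes by elements of $\mathcal T'\Omega^1$. The new forms are smooth, and by continuity they have type $(1,0)$ for the lift of $J'$. The reverse inclusion is symmetric.

(c) By (1), the field preserves $\mathcal C$. Along its flow, the generators of $\mathcal C$ satisfy a linear ordinary differential equation, so the flow preserves $\mathcal C$ too. Evaluate (3) on the lifted field.

(d) Subtract a $(0,1)$-field to arrange that $\xi\bar z_i=0$ for all $i$. Then $\xi$ is a combination of the $\partial_{z_i}$ and $\partial_y$, each of which lifts after multiplication by $t$. Formula (2) is the Leibniz rule.

(e) This is the usual argument [McD]. The exceptional ideal is the sheaf of sections of a line bundle that is trivial off $p^{-1}C$ and equals $\mathcal O(1)$ on the fibers. A Hermitian metric on the normal bundle of $C$ gives it a positively curved connection along each fiber. Extend these to a unitary connection that is flat outside a compact subset of the given neighborhood. Let $\eta$ be its Chern form.

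The quantity $p^*\omega(v,\widetilde Jv)$ is nonnegative. For $v\ne0$ it vanishes only if $v$ is tangent to a fiber, and then $\eta(v,\widetilde Jv)>0$. By compactness, $p^*\omega+\varepsilon\eta$ tames $\widetilde J$ for small $\varepsilon>0$. ∎

## 3. Marked ideals

A *datum* $\mathbf D=(\mathcal N,E,\mathcal I,d)$, on the germ of $M$ along a compact set $K$, consists of:

* a smooth ideal $\mathcal N$ whose zero set $N$ has constant dimension;
* an ordered list $E=(\mathcal E_1,\dots,\mathcal E_r)$ of smooth ideals of codimension one, such that at each point of $N$ the generators of $\mathcal N$ and of the $\mathcal E_i$ vanishing there are independent;
* an ideal $\mathcal I\subset\mathcal A/\mathcal N$ whose zero set is nowhere dense in $M$, and an integer $d\ge1$.

We require that some $J$ make all these ideals holomorphic. Such a $J$ is called *adapted*, and it is not part of the datum. The *support* is
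$$\operatorname{supp}(\mathcal I,d)=\{x\in N:\operatorname{ord}_x\mathcal I\ge d\}.$$

For an adapted $J$, an *admissible center* is a smooth holomorphic ideal $\mathcal C\supset\mathcal N$ whose zero set lies in the support and which has normal crossings with $E$. This last condition means that near each zero of $\mathcal C$, the ideals $\mathcal C$, $\mathcal N$ and the $\mathcal E_i$ through that point are generated by subsets of one independent set of functions.

The *transform* of the datum has
$$\mathcal N'=t^{-1}p^*\mathcal N,\qquad\mathcal I'=t^{-d}p^*\mathcal I,\qquad K'=p^{-1}K.$$
Its list consists of the strict transforms of the $\mathcal E_i$, followed by $(t)$.

Lemma 2.2(a) permits the division by $t^d$. The quotient is unique because $t$ is not a zero divisor modulo $\mathcal N'$, by Malgrange's theorem. Since $(t)$ and $p^*\mathcal I$ are holomorphic, so is $\mathcal I'$, and likewise for the other ideals. The blow-up charts show that the independence conditions persist. Thus the transform is a datum, with $\widetilde J$ adapted.

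Subscripts $j$ denote transforms after $j$ blow-ups. A *resolution* is a finite admissible sequence after which the support misses $K_j$. Blow-ups whose centers miss $K_j$ are called *empty* and are omitted.

**Theorem 3.1.** One can assign a sequence of blow-ups $\mathbf R(\mathbf D)$ to each datum so that:

1. it is a resolution for every adapted $J$;
2. for every local diffeomorphism $g:(M',K')\to(M,K)$ with $g(K')\subset K$, one has $\mathbf R(g^*\mathbf D)=g^*\mathbf R(\mathbf D)$ after omitting empty blow-ups;
3. deleting members of $E$ that miss $K$ does not change it.

Since centers lie in the support, we may always replace $K$ by its intersection with the support. We need two lemmas.

**Lemma 3.2.** A sequence admissible for $(\mathcal I,d)$ is admissible for $(D^i\mathcal I,d-i)$ for $0\le i<d$, and $(D^i\mathcal I)_j\subset D^i(\mathcal I_j)$.

*Proof.* By induction it suffices to treat one derivative and one blow-up. Fields of type $(0,1)$ preserve $\mathcal I$. So $D\mathcal I$ is generated by $\mathcal I$ and by derivatives $\xi f$, where $\xi$ is as in Lemma 2.3(d) and preserves $\mathcal N$. Formula (2) with $m=1$ shows that $\widetilde\xi$ preserves $\mathcal N'$. With $m=d$ it shows that $t^{1-d}\xi f\in D(\mathcal I')$. ∎

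Following [Ko], put
$$\mathcal T=D^{d-1}\mathcal I,\qquad \mathcal W=\sum_{\sum_i(d-i)c_i\ge d!}\ \prod_{i=0}^{d-1}(D^i\mathcal I)^{c_i}.$$
These ideals are holomorphic. We transform them with marks $1$ and $d!$ respectively. Differentiating one of the products lowers its weight $\sum(d-i)c_i$ by at most one, so
$$\mathcal T\cdot D\mathcal W\subset\mathcal W.\tag{4}$$

**Lemma 3.3.** Let $\mathcal S$ be a smooth ideal, locally of the form $\mathcal N+(z)$ and of codimension one more than $\mathcal N$. It need not be holomorphic. Consider a sequence admissible for $(\mathcal I,d)$ in which every center $\mathcal C_j$ contains $\mathcal S_j$, where $\mathcal S_{j+1}=t^{-1}p^*\mathcal S_j$. Then at every $x\in V(\mathcal S_j)$,
$$\operatorname{ord}_x\mathcal I_j\ge d\iff\operatorname{ord}_x(\mathcal W_j\bmod\mathcal S_j)\ge d!.$$

*Proof.* The forward implication follows from Lemma 3.2.

For the converse, put $\mathcal P_i=(D^i\mathcal I)_j$, and let $z$ be a local generator of $\mathcal S_j$ modulo $\mathcal N_j$. We claim that near $x$ there is a field $\zeta$ preserving $\mathcal N_j$ with
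$$(\zeta z)(x)\ne0,\qquad\zeta\mathcal P_i\subset\mathcal P_i+\mathcal P_{i+1}\quad(i\le d-2).$$
This is clear for $j=0$. At a point of the next center, subtracting a $(0,1)$-field preserves both properties, because $z\in\mathcal C_j$ and the ideals $\mathcal C_j$ and $\mathcal P_i$ are holomorphic. We may therefore lift $t\zeta$ by Lemma 2.3(d). Formula (2), with $m=1$ and $m=d-i$, gives the two properties at the next stage. This proves the claim.

The ideal $\mathcal W_j$ contains $\mathcal P_i^{d!/(d-i)}$. Our hypothesis thus implies that $\mathcal P_i$ has order at least $d-i$ modulo $z$. So for $f\in\mathcal I_j$ and $k<d$, the function $\zeta^kf$ has order at least $d-k$ modulo $z$.

Let $R$ be the ring of Taylor series at $x$ modulo $\mathcal N_j$. Since $(\zeta z)(x)\ne0$, the map
$$R\longrightarrow(R/z)[[\tau]],\qquad f\longmapsto\sum_k(\zeta^kf\bmod z)\,\tau^k/k!$$
is an isomorphism. Hence $\operatorname{ord}_xf\ge d$. ∎

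## 4. Proof of Theorem 3.1

We use induction on $\dim N$. If $\dim N=0$, Lemma 2.2(a) shows that at each point $\mathcal I$ is zero or the unit ideal. Blowing up $\mathcal N$ at the points of the first kind resolves the datum.

Assume the theorem in lower dimensions. We construct three procedures, each satisfying properties 1–3 on its class of data.

### Step 1. Data with a transverse maximal contact

A *maximal contact* at a point of the support is a function $z\in\mathcal T$ that is independent of the generators of $\mathcal N$ and of the $\mathcal E_i$ through that point. Assume that $K$ lies in the support and that maximal contacts exist at all its points.

**Construction for a given $z$.** Suppose first that one function $z$ works along all of $K$. Set
$$\mathcal S=\mathcal N+(z),\qquad\mathbf D_z=(\mathcal S,\ E,\ \mathcal W\bmod\mathcal S,\ d!).$$
We must find a structure adapted to $\mathbf D_z$.

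Let $J$ be adapted to $\mathbf D$. Choose a $(1,0)$-field $\zeta$ with $\zeta z=1$ that preserves $\mathcal N$ and every $\mathcal E_i$. Such fields exist locally by independence, and they patch by a partition of unity. Define $J_z$ by
$$T^{0,1}_{J_z}=\{\xi-(\xi z)\zeta:\ \xi\in T_J^{0,1}\}.\tag{5}$$
Since $\xi z\in\mathcal T$, which vanishes on $K$, this is an almost complex structure near $K$. Its $(1,0)$-forms are $\theta+\theta(\zeta)\bar\partial_Jz$ for $\theta\in\Omega_J^{1,0}$. Thus $J_z\equiv J\bmod\mathcal T$.

The fields (5) annihilate $z$ and preserve $\mathcal N$ and the $\mathcal E_i$. They preserve $\mathcal W$ by (4). So $J_z$ is adapted to $\mathbf D_z$, and $\mathbf R(\mathbf D_z)$ is defined by induction. This sequence does not depend on $J$ or $\zeta$.

**The sequence resolves $\mathbf D$ for the original $J$.** Suppose that its first $j$ blow-ups are $J$-admissible for $\mathbf D$, and that the lifts of $J$ and $J_z$ are congruent modulo $\mathcal T_j$.

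By Lemma 3.3, the next center lies in $\operatorname{supp}(\mathcal I_j,d)$. By Lemma 3.2, $\mathcal T_j$ vanishes on it. The ideal $\mathcal T_j$ is holomorphic for both structures, so Lemma 2.2(a) for the lift of $J_z$ gives $\mathcal T_j\subset\mathcal C_j$. The congruence now shows that $\mathcal C_j$ is also holomorphic for the lift of $J$.

The center has the required normal crossings: in an independent set for $\mathcal C_j$, $\mathcal S_j$ and the divisors, choose the generators of $\mathcal S_j$ to include generators of $\mathcal N_j$. It is therefore $J$-admissible for $\mathbf D$. Lemma 2.3(b) carries the congruence to the next stage.

Finally, $\mathcal S_j\subset\mathcal T_j$, so the support of $\mathcal I_j$ always lies in $V(\mathcal S_j)$. By Lemma 3.3, it misses $K_j$ at the end of the sequence.

**Independence of $z$.** Let $z_0,z_1$ be two choices, and work near a point $x\in K$. After replacing $z_1$ by $-z_1$ if necessary, every
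$$z_\lambda=(1-\lambda)z_0+\lambda z_1,\qquad0\le\lambda\le1,$$
is a maximal contact at $x$.

Choose the structures $J_{z_\lambda}$ smoothly in $\lambda$. Then choose fields $\zeta'_\lambda$ of type $(1,0)$ for $J_{z_\lambda}$ that satisfy $\zeta'_\lambda z_\lambda=1$ and annihilate fixed generators of $\mathcal N$ and the $\mathcal E_i$. Put
$$\eta_\lambda=(z_0-z_1)\zeta'_\lambda,\qquad v_\lambda=\eta_\lambda+\bar\eta_\lambda.$$
The field $\eta_\lambda$ preserves $\mathcal W$ by (4). The field $\bar\eta_\lambda$ is of the form (5). Hence the real field $v_\lambda$ preserves $\mathcal N$, $E$ and $\mathcal W$, is $\mathcal T$-small for $J$, and satisfies $v_\lambda z_\lambda=z_0-z_1$.

This field vanishes on the support. So its time-one map $\psi$ is defined near $x$ and fixes the support pointwise. It satisfies $\psi^*z_1=z_0$, and therefore $\psi^*\mathbf D_{z_1}=\mathbf D_{z_0}$. Repeated application of Lemma 2.3(c) shows that $\psi$ also preserves every center of $\mathbf R(\mathbf D_{z_1})$.

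Cover $K$ by finitely many compact subsets near which such maps exist, and form the disjoint union of their neighborhoods. The inclusions and the maps $\psi$ give two local diffeomorphisms $\iota,\psi$ from this union to $M$. Both cover $K$, so pulling back omits no blow-up. By property 2 in lower dimension,
$$\iota^*\mathbf R(\mathbf D_{z_0})=\psi^*\mathbf R(\mathbf D_{z_1})=\iota^*\mathbf R(\mathbf D_{z_1}).$$
Thus the two sequences agree.

**Gluing.** In general, cover $K$ by finitely many compact subsets on whose neighborhoods maximal contacts exist. Apply the construction to the disjoint union $M'$ of these neighborhoods. By property 2 and independence of $z$, the two pullbacks to $M'\times_MM'$ agree step by step. The centers therefore descend to the germ of $M$ along $K$.

Comparison on a common refinement shows that the result is independent of the cover and satisfies property 2. Properties 1 and 3 follow from the construction.

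### Step 2. Data with $\operatorname{ord}\mathcal I\le d$ along $K\cap N$

Call the initial members $\mathcal E_1,\dots,\mathcal E_r$ of $E$ *old*. For $i=1,\dots,r$ in turn, apply the inductive hypothesis to
$$(\mathcal N+\mathcal E_i,\ E\setminus\{\mathcal E_i\},\ \mathcal W\bmod(\mathcal N+\mathcal E_i),\ d!).$$
Here every entry, including $\mathcal W$, is formed afresh from the current transform of $\mathbf D$. By Lemma 3.3, this sequence is admissible for $\mathbf D$ and separates the support from the strict transform of $\mathcal E_i$. Later blow-ups keep them disjoint. Eventually the support meets no old divisor.

We claim that Step 1 now applies. Initially $\mathcal T$ has order one at each point of the support, so it contains a function $z$ independent of the generators of $\mathcal N$.

Suppose that at some stage $z\in\mathcal T_j$ is independent of the generators of $\mathcal N_j$ and of the new divisors. Since $\mathcal T_j\subset\mathcal C_j$, we can choose generators of $\mathcal C_j$ that include $z$, the generators of $\mathcal N_j$, and the equations of the new divisors containing the center. The blow-up charts show that $z/t$ has the same independence property wherever $\mathcal T_{j+1}$ vanishes.

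Lemma 3.2 gives $\mathcal T_j\subset D^{d-1}\mathcal I_j$, which proves the claim. Apply Step 1 to finish.

### Step 3. Arbitrary data

First blow up $\mathcal N$ along the components of $N$ where $\mathcal I=0$. This removes those components. By Lemma 2.2(b), $\mathcal I$ now has finite order everywhere. Repeated use of Lemma 2.2(a) gives a unique factorization
$$\mathcal I=\Big(\prod\mathcal E_i^{a_i}\Big)\mathcal R.$$
Each $a_i$ is locally constant on $N\cap V(\mathcal E_i)$. The *residual ideal* $\mathcal R$ is holomorphic and vanishes on no nonempty open subset of any $N\cap V(\mathcal E_i)$. This factorization commutes with restriction to open sets.

Let $s$ be the maximum order of $\mathcal R$ on $K\cap\operatorname{supp}(\mathcal I,d)$. If $s>0$, apply Step 2 to
$$(\mathcal R^d+\mathcal I^s,\ ds),$$
whose order along $K\cap N$ is at most $ds$. Its transforms are $\mathcal R_j^d+\mathcal I_j^s$, where $\mathcal R$ has mark $s$. Their supports are $\operatorname{supp}(\mathcal R_j,s)\cap\operatorname{supp}(\mathcal I_j,d)$, so the sequence is admissible for $\mathbf D$.

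The ideals $\mathcal I_j$ and $\mathcal R_j$ differ by monomial factors. They therefore have the same residual ideal, and it contains $\mathcal R_j$. Hence $s$ has decreased at the end of the sequence. Repeat until $s=0$ or the support misses $K$.

If $s=0$, replace $K$ by its intersection with the support. Then $\mathcal I$ is monomial near $K$. Split each $N\cap V(\mathcal E_i)$ into *pieces* according to the value of $a_i$, and order the pieces by $(i,a_i)$.

Call a set of pieces *heavy* if its intersection meets $K$ and its exponents sum to at least $d$. Among heavy sets, take those of least size, then those of largest sum, and then the lexicographically first. Blow up its intersection, and put the new piece last.

The new exponent is the chosen sum minus $d$. By minimality of size, this is smaller than each exponent in the chosen set. After the blow-up, the chosen set has empty intersection. Any heavy set containing the new piece must omit a member of the chosen set. Exchanging the new piece for that member gives a formerly heavy set of the same size and larger sum.

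So the least size, which is at most $\dim_{\mathbb C}N$, never decreases. While it stays constant, either the largest sum or the number of sets attaining it decreases. The process therefore ends with no heavy sets, and the datum is resolved.

Steps 2 and 3 are independent of $J$. They also satisfy properties 2 and 3. Each operation, after pullback, is either empty or is the next operation prescribed for the pulled-back datum. Divisors missing $K$ contribute only empty operations. ∎

## 5. Proof of Theorem A and its corollary

**Part 1.** Apply Theorem 3.1 to $(0,\varnothing,\mathcal I,1)$ with $K=X$. The final transform is the unit ideal, so $p^*\mathcal I$ is a monomial in the exceptional ideals.

**Part 2.** Let $k$ be the complex codimension of $X^{\rm reg}$. Let $\mathcal F$ be generated by $\mathcal I$ and all $k\times k$ determinants $\det(\xi_af_b)$, where $f_b\in\mathcal I$ and the $\xi_a$ are vector fields. By the Leibniz rule, $\mathcal F$ is holomorphic.

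We claim that $V(\mathcal F)=X\setminus X^{\rm reg}$. Clearly $\mathcal F$ has no zeros on $X^{\rm reg}$. Conversely, suppose $f_1,\dots,f_k\in\mathcal I$ are independent at $x\in X$. Choose $(1,0)$-fields $\zeta_b$ with $\zeta_bf_a=\delta_{ab}$, and replace each $(0,1)$-field $\xi$ by $\xi-\sum(\xi f_b)\zeta_b$. This changes $J$ only modulo $\mathcal I$, and makes $\mathcal N=(f_1,\dots,f_k)$ holomorphic. The set $X^{\rm reg}$ meets every neighborhood of $x$, and by dimension it is open in $V(\mathcal N)$. Lemma 2.2(a) gives $\mathcal I=\mathcal N$ near $x$. This proves the claim.

In the sequence from part 1, let $C_j$ be the first center meeting $X^{\rm reg}$, say at $x$. For any other $x'\in X^{\rm reg}$, the germ of $(M,\mathcal I)$ along $\{x,x'\}$ has an automorphism exchanging the two points. Property 2 implies that $x'\in C_j$. Thus $C_j$ contains $X^{\rm reg}$.

Stop before blowing up $C_j$. Let $Y$ be the union of its components that meet $X^{\rm reg}$, with ideal $\mathcal Y$. No component of $Y$ lies in an exceptional divisor, so normal crossings implies that $Y$ is transverse to $E$. Apply Theorem 3.1 along $Y$ to
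$$(\mathcal Y,\ E,\ p_j^*\mathcal F\bmod\mathcal Y,\ 1),$$
where $p_j:M_j\to M$ is the blow-down.

All centers lie over $X\setminus X^{\rm reg}$. The final transform $\widetilde X$ of $Y$ is smooth and transverse to the exceptional divisors. The ideal $\mathcal F$ is monomial on it. So the complement of those divisors in $\widetilde X$ is exactly $X^{\rm reg}$.

**Part 3.** Apply Lemma 2.3(e) at each blow-up. ∎

**Proof of the corollary.** In part 1, remove the earlier exceptional divisors from each center. The remaining sets map isomorphically onto almost complex submanifolds that partition $X$.

For a section $\sigma$, the divisor of $p^*\sigma$ is $\sum a_iE_i$, and $p$ has degree one. Hence $c_1(L)$ is dual to $\sum a_ip_*[E_i]$. Call $E_i$ *contracted* if $p|_{E_i}$ is nowhere immersive. By complex linearity, such a map has rank at most $\dim M-4$. By Sard's theorem its image has at most that dimension, so it contributes zero.

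It remains to show that the other components cover $X$. At $x\in X$, the leading Taylor term of $\sigma$ is a nonzero $J_x$-holomorphic polynomial. In a chart, $\sigma$ therefore has positive winding number on the boundary of every small disc about $x$ in a suitable complex line. Every nearby parallel disc meets $X$.

Project along this line to $\mathbb R^{\dim M-2}$. The images of the contracted components project to a null set, by Sard's theorem. So the images of the other components meet every neighborhood of $x$. By compactness, they contain $x$. ∎

## 6. Proof of Theorem B

For a singular quotient, first apply the partial desingularization of Meinrenken and Sjamaar [MeS, §4]. It produces a compact symplectic orbifold in finitely many steps. Each step replaces an arbitrarily small cone-bundle neighborhood of a closed singular stratum by its symplectic cut.

Rescaling the cone coordinate, as in Step 2 below, gives a continuous map back to $X$. This map is a diffeomorphism over $X^\circ$ and a symplectomorphism over $X\setminus U$. It therefore suffices to treat a compact effective symplectic orbifold $X$.

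### Step 1. Blowing up to a torus quotient

We keep a list of complex line orbibundles $L_1,\dots,L_r$, initially empty. Let $\Gamma_x^0$ be the subgroup of the isotropy group $\Gamma_x$ that acts trivially on all their fibers. Suppose that $m=\max_x|\Gamma_x^0|>1$, and put
$$S=\{x:|\Gamma_x^0|=m\}.$$

In a linear symplectic chart $V/\Gamma_x$, one has $\Gamma_v^0=\Gamma_v\cap\Gamma_x^0$. So $S$ is closed, and near $x\in S$ its preimage is the fixed subspace $V^{\Gamma_x^0}$. This subspace is symplectic. It is $\Gamma_x$-invariant because $\Gamma_x^0$ is normal, and it is proper because $X$ is effective. Thus $S$ is an embedded symplectic suborbifold of positive codimension.

Blow up $S$ symplectically, using Example (b) and Lemmas 2.1 and 2.3. These constructions work equivariantly in orbifold charts, since the auxiliary choices can be averaged. Pull back the $L_i$, and add the line bundle dual to the exceptional ideal. Its fiber at a normal line $\ell$ is $\ell$ itself.

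At that point, the new group $\Gamma^0$ consists of the elements of the old one that fix $\ell$ pointwise. This is a proper subgroup, since the normal space has no nonzero $\Gamma_x^0$-invariant vector. Hence $m$ decreases.

After finitely many steps, every isotropy group acts faithfully on $\bigoplus L_i$. The fiber product $Y$ of the unit circle bundles is then a closed manifold. The modified orbifold is $Y/T$, where the torus $T$ acts with finite stabilizers.

### Step 2. Removing the stabilizers

Torus quotients were resolved in [NP]. We give a short argument that also supplies the required map.

Let $m>1$ be the largest order of a stabilizer. Choose $g\ne1$ in a stabilizer of that order. The fixed set $F=Y^g$ is $T$-invariant, and $F/T$ is a closed symplectic suborbifold. Give the normal bundle of $F$ an invariant compatible Hermitian structure, and decompose it as
$$\nu=\bigoplus_{0<a<1}\nu_a,\qquad g|_{\nu_a}=e^{2\pi ia}.$$

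By the symplectic neighborhood theorem, a neighborhood of $F/T$ is identified with a neighborhood of the zero section in $\nu/T$. The form there is the coupling form of a unitary connection preserving this decomposition. The Hamiltonian
$$h(v)=\pi\sum_a a|v_a|^2$$
generates the flow $\phi_\tau(v)=\sum e^{2\pi ia\tau}v_a$. Since $\phi_1=g$, this is a circle action on $\nu/T$. Let $X'$ be the symplectic cut [Le] obtained by removing $\{h<\varepsilon\}$ and collapsing the circle orbits in $\{h=\varepsilon\}$.

**The cut is again a torus quotient.** Choose $\xi\in\operatorname{Lie}T$ with $\exp\xi=g$. Then $\sigma_\tau=\exp(-\tau\xi)\phi_\tau$ is a circle action on $\nu$ commuting with $T$. Glue
$$\{(v,w)\in\nu\times\mathbb C:\ h(v)-\pi|w|^2=\varepsilon,\ h(v)<2\varepsilon\}$$
to $(Y\setminus\{h\le\varepsilon\})\times\mathbb R/\mathbb Z$ by the map $(v,|w|e^{2\pi i\tau})\mapsto(\sigma_\tau v,\tau)$, for $w\ne0$. The result is a closed manifold $Y'$.

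A new circle acts by $(\sigma_{-\tau}v,e^{2\pi i\tau}w)$ on the first piece and by translation on the second. We have $X'=Y'/(T\times S^1)$.

**The new stabilizers are smaller.** Let $v$ lie over $y\in F$. Elements of the stabilizer of $(v,0)$ correspond to pairs $(\gamma,\tau)\in T_y\times[0,1)$ with $\gamma v=\phi_\tau v$.

Choose a nonzero $T_y$-weight component of $v$. Let $\chi$ be its character, with $\chi(g)=e^{2\pi ia}$. Every such pair satisfies $\chi(\gamma)=e^{2\pi ia\tau}$. Since $e^{2\pi ia}$ lies in the image of $\chi$, this equation has exactly $a|T_y|$ solutions. The stabilizer therefore has order less than $m$.

All other stabilizers are old ones that do not contain $g$. So the finite number of stabilizer subgroups of order $m$ has decreased. Iterating, we reach a free action, and hence a closed symplectic manifold.

**The map.** Choose a smooth nondecreasing function $\kappa$ on $[\varepsilon,2\varepsilon]$ that vanishes exactly at $\varepsilon$ and equals $1$ near $2\varepsilon$. The rescaling $v\mapsto\kappa(h(v))v$, extended by the identity, induces a continuous surjection $X'\to X$. It is a diffeomorphism over the complement of $F/T$.

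Every modification in the two steps takes place along points with nontrivial isotropy, and these lie over the original set $X\setminus X^\circ$. Each change of symplectic form can be confined to the preimage of $U$. The composite map proves Theorem B. ∎

## 7. A symplectic stratified space with no resolution

In [MjS], a symplectic stratified space is a Whitney stratified subset of a manifold, together with an ambient smooth two-form that is symplectic on each stratum.

**Proposition.** There is a compact four-dimensional symplectic stratified space with one singular point for which the conclusion of Theorem B fails.

*Proof.* We use an overtwisted cone, as in [EM]. Embed a closed overtwisted contact three-manifold $Q$ in a standard contact sphere $S^{2N-1}$, using Gromov's contact embedding theorem [Gr, §3.4.3]. The cone on $Q$ in $\mathbb C^N$ is Whitney stratified. Away from its vertex it is the symplectization of $Q$.

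Truncate the cone and attach a concave symplectic filling of $Q$, which exists by [EH]. Embed the resulting compact space in $\mathbb C^N\times\mathbb R^l$ for large $l$, keeping the given embedding near the vertex. Its form is the restriction of the standard form near the vertex. It therefore extends smoothly to the ambient space by a partition of unity.

In a resolution supported sufficiently near the vertex, the preimage of the truncated cone would be a strong symplectic filling of $Q$. By the Eliashberg–Gromov theorem [El], an overtwisted contact manifold has no such filling. ∎
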